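# A short proof of the dual Derrida–Retaux conjecture, with the exact decay rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Hu and Shi proved that the mean of the subcritical Derrida–Retaux system decays exponentially, with upper and lower rates both of order $(p_c-p)^{1/2+o(1)}$. Their proof rests on fine estimates for the critical system. We give a short, self-contained proof based on one observation: suitably normalised, the generating function satisfies the same scalar recursion at two different points. The proof also shows that the decay rate exists, determines it for every $p<p_c$, and shows that it is asymptotic to an explicit constant times $(p_c-p)^{1/2}$.

## 1. Introduction

Fix an integer $m\ge2$. Let $X^*$ be a random variable with values in $\{1,2,\dots\}$ such that $\mathbf P(X^*\ge2)>0$ and

$$
\mathbf E\,u^{X^*}<\infty\quad\text{for some }u>m. \tag{1}
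$$

Let $X_0$ have law $(1-p)\delta_0+p\,\mathscr L(X^*)$. The Derrida–Retaux system [6, 7] is defined by

$$
X_{n+1}=(X_{n,1}+\dots+X_{n,m}-1)^+, \tag{2}
$$

where the $X_{n,i}$ are independent copies of $X_n$. Collet, Eckmann, Glaser and Martin [6] (see also [2]) located its phase transition at

$$
p_c=\frac1{1+\mathbf E\big[((m-1)X^*-1)\,m^{X^*}\big]}.
$$

We take this formula as the definition of $p_c$. Throughout, $0<p<p_c$ and $\varepsilon=p_c-p$.

### Previous results

The Derrida–Retaux conjecture concerns the free energy as $p\downarrow p_c$, and its exponent $1/2$ was established in [1]. The *dual conjecture* of Chen, Hu and Shi [4] says that $\kappa(p)=-\lim_n\frac1n\log\mathbf EX_n$ exists and equals $\varepsilon^{1/2+o(1)}$ as $p\uparrow p_c$. Their main result is the following weaker form.

**Theorem A** ([4, Theorem 1.1]). *There is $c>0$ such that, for all $\varepsilon\in(0,p_c)$,*

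$$
-\varepsilon^{1/2+o(1)}\le\liminf_{n\to\infty}\frac1n\log\mathbf EX_n\le\limsup_{n\to\infty}\frac1n\log\mathbf EX_n\le-c\,\varepsilon^{1/2},
$$

*where $o(1)\to0$ as $\varepsilon\to0$.*

To our knowledge this is the best result available, and the proof in [4] is the only one. Its upper bound uses a recursion for third derivatives of the generating function, together with estimates at criticality from [2] and [5]. Its lower bound couples the system to the critical one, counts open paths, and relies on the $n^{-2+o(1)}$ survival estimates of [3]. The existence of $\kappa(p)$ is left open as Problem 4.1 of [4].

Precise asymptotics are known for exactly solvable variants with special initial laws, in continuous time [8] and with a geometric number of summands [9]. These variants do not include (2).

### What is new

Put $\sigma(z)=1+z+\dots+z^{m-1}$. For $z>1$ define

$$
\Psi(z)=1+\frac{\mathbf E\,\sigma(z)^{X^*}-z\,\mathbf E\,\sigma(1/z)^{X^*}}{z-1},
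$$

where the value $+\infty$ is allowed, and let

$$
z_p=\sup\{z>1:\ p\,\Psi(z)<1\}.
$$

**Theorem 1.** *Assume (1).*

(i) *For every $p\in(0,p_c)$ we have $1<z_p<\infty$, and*

$$
\lim_{n\to\infty}\frac1n\log\mathbf EX_n=-\kappa(p),\qquad\text{where}\quad\kappa(p)=\log\frac{\sigma(z_p)}m .
$$

(ii) *As $p\uparrow p_c$, we have $\kappa(p)\sim K\sqrt{p_c-p}$, where*

$$
K=\frac1{p_c}\left(\frac6{\mathbf E\big[X^*(X^*+1)((m-1)X^*-1)\,m^{X^*}\big]}\right)^{1/2}\in(0,\infty).
$$

(iii) *The limit in (i) is unchanged if $\mathbf EX_n$ is replaced by $\mathbf P(X_n\ge1)$, or by $\mathbf E\,u^{X_n}-1$ for any $u\in(1,\sigma(z_p))$.*

Theorem 1 implies Theorem A. The lower bound is immediate from (i) and (ii). For the upper bound, $\kappa$ is positive and nonincreasing in $p$, so (ii) gives $\inf_{0<\varepsilon<p_c}\kappa(p_c-\varepsilon)/\sqrt\varepsilon>0$.

Theorem 1 also proves the full dual conjecture and solves Problem 4.1 of [4]. Part (iii) contains Propositions 2.1 and 3.1 of [4].

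The proof uses no result from the literature and never considers the critical system. Its main new ingredient is identity (4) below. Ideas borrowed from earlier work are credited in Section 6.

## 2. The two-point identity

For $u\ge1$ let $H_n(u)=\mathbf E\,u^{X_n}\in[1,\infty]$, and let $c_n=\mathbf P(X_n=0)^m$. For every integer $k\ge0$ we have $u\cdot u^{(k-1)^+}=u^k+(u-1)\mathbf 1_{\{k=0\}}$. Hence (2) gives

$$
u\,H_{n+1}(u)=H_n(u)^m+(u-1)\,c_n. \tag{3}
$$

In Sections 2–4 we fix $z>1$ and set

$$
s=\sigma(z),\qquad t=\sigma(1/z),\qquad a_n=H_n(s),\qquad b_n=z\,H_n(t).
$$

Then $1<t<m<s$, $a_n\ge1$ and $b_n\ge z$. The definition of $\sigma$ gives

$$
z^{m-1}t=s,\qquad z^m(t-1)=s-1 .
$$

Write (3) at $u=s$. Then write it at $u=t$ and multiply by $z^m$. We obtain the same recursion twice:

$$
s\,a_{n+1}=a_n^m+(s-1)c_n,\qquad s\,b_{n+1}=b_n^m+(s-1)c_n .
$$

If $a_0<\infty$, then all $a_n$ and $b_n$ are finite, and subtraction eliminates the unknown $c_n$. With $d_n=b_n-a_n$, we get

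$$
d_{n+1}=d_n\cdot\frac{a_n^{m-1}+a_n^{m-2}b_n+\dots+b_n^{m-1}}s. \tag{4}
$$

In particular, **the sign of $d_n$ does not depend on $n$**. The next two sections show that this sign decides how $\mathbf EX_n$ compares with $(m/s)^n$.

## 3. The upper bound

**Proposition 2.** *If $a_0<b_0$, then there is $C<\infty$ such that, for all $n$,*

$$
(s-1)\,\mathbf EX_n\le a_n-1\le C\,(m/s)^n .
$$

*Proof.* The first inequality follows from $s^k-1\ge(s-1)k$.

Since $a_n\ge1$ and $b_n\ge z$, the numerator in (4) is at least

$$
a_n+z+\dots+z^{m-1}=s+(a_n-1).
$$

As $d_0>0$, the sequence $(d_n)$ is therefore nondecreasing, and

$$
d_{n+1}-d_n\ge\frac{d_0}s\,(a_n-1).
$$

It is also bounded, because $t<s$:

$$
d_n=\mathbf E\big(z\,t^{X_n}-s^{X_n}\big)\le\sup_{k\ge0}\,(z\,t^k-s^k)<\infty .
$$

Hence $\sum_n(a_n-1)<\infty$, and so $\prod_na_n<\infty$. Finally, (3) and $c_n\le1$ give

$$
a_{n+1}-1\le\frac{a_n^m-1}s\le\frac ms\,a_n^{m-1}\,(a_n-1).
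$$

Iterating proves the claim with $C=(a_0-1)\prod_na_n^{m-1}$. ∎

## 4. The lower bound

Let $\rho=\liminf_{n}(\mathbf EX_n)^{1/n}$. We first show that $\rho$ controls the tails of all the $X_N$ at once.

**Lemma 3.** *For all integers $N\ge0$ and $j\ge1$, we have $\mathbf P(X_N\ge j+2)\le(\rho/m)^j$.*

*Proof.* For $k\ge0$ and $x_1,\dots,x_m\ge0$ we have $(\sum_ix_i-k-1)^+\ge\sum_i(x_i-k-1)^+$. So (2) gives $\mathbf E(X_{n+1}-k)^+\ge m\,\mathbf E(X_n-k-1)^+$. By iteration,

$$
\mathbf EX_{n+k}\ge m^k\,\mathbf E(X_n-k)^+\ge m^k\,\mathbf P(X_n>k)\qquad(n,k\ge0). \tag{5}
$$

Put $q=\mathbf P(X_N\ge j+2)$. For large $n$, let $r=\lceil n/j\rceil$ and $\ell=\lceil\log_2r\rceil$, so that $r\le2^\ell\le2r$.

Keeping only two summands in (2) gives $X_{i+1}-1\ge(X_{i,1}-1)+(X_{i,2}-1)$ for all $i$. Hence $X_{N+\ell}-1$ stochastically dominates $\xi_1+\dots+\xi_{2^\ell}-2^\ell$, where the $\xi_i$ are independent copies of $X_N$. If $\xi_1,\dots,\xi_r$ are all at least $j+2$, this expression is at least $r(j+2)-2r\ge n$. Therefore

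$$
\mathbf P(X_{N+\ell}>n)\ge q^r .
$$

Apply (5) from time $N+\ell$ with $k=n-N-\ell$, which lies in $[0,n]$ for large $n$. We get

$$
\mathbf EX_n\ge m^{\,n-N-\ell}\,q^{\,r}.
$$

Since $\ell=O(\log n)$ and $r/n\to1/j$, taking $n$-th roots gives $\rho\ge m\,q^{1/j}$. ∎

**Proposition 4.** *If $\rho<m/s$, then $a_0<b_0$.*

*Proof.* By Lemma 3, for all $n\ge0$ and $k\ge3$,

$$
s^k\,\mathbf P(X_n=k)\le s^2\,(s\rho/m)^{k-2}.
$$

As $s\rho/m<1$, the series $a_n=\sum_ks^k\,\mathbf P(X_n=k)$ are all dominated termwise by one convergent series. In particular $a_0<\infty$, so (4) applies.

Since $\rho<1$, we have $\mathbf P(X_n\ge1)\le\mathbf EX_n\to0$ along a subsequence. By dominated convergence, $a_n\to1$ along that subsequence. So $a_n<z\le b_n$ for some $n$. The sign of $d_n$ is constant, and therefore $a_0<b_0$. ∎

## 5. Proof of Theorem 1

It remains to find the values of $z$ for which $a_0<b_0$. This involves only the initial law. Expand

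$$
W(z):=\mathbf E\,\sigma(z)^{X^*}=1+\sum_{j\ge1}w_jz^j .
$$

The coefficients are nonnegative, and $w_2>0$ because $\mathbf P(X^*\ge2)>0$. By (1), the radius of convergence exceeds $1$. For $z>1$,

$$
a_0=1-p+p\,W(z),\qquad b_0=z\,\big(1-p+p\,W(1/z)\big)<\infty .
$$

Thus $b_0-a_0=(z-1)(1-p\Psi(z))$, where both sides may be $-\infty$. It follows that

$$
a_0<b_0\iff p\,\Psi(z)<1. \tag{6}
$$

With $z=e^h$, we have

$$
\Psi(z)=\sum_{j\ge1}w_j\,\frac{z^j-z^{1-j}}{z-1}=\sum_{j\ge1}w_j\Big(1+2\sum_{i=1}^{j-1}\cosh(ih)\Big).
$$

So $\Psi$ is nondecreasing on $(1,\infty)$, is strictly increasing where it is finite, and tends to $\infty$ as $z\to\infty$. The last series is even and analytic in $h$ near $0$. Hence

$$
\Psi(e^h)=\alpha+\beta h^2+O(h^4), \tag{7}
$$

where

$$
\alpha=\sum_{j\ge1}(2j-1)\,w_j,\qquad\beta=\frac16\sum_{j\ge1}j(j-1)(2j-1)\,w_j>0 .
$$

Since $\sigma(1)=m$ and $\sigma'(1)=m(m-1)/2$,

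$$
\alpha=1+2W'(1)-W(1)=1+\mathbf E\big[((m-1)X^*-1)\,m^{X^*}\big]=\frac1{p_c}.
$$

**Proof of (i).** We have $\Psi(1+)=1/p_c<1/p$ and $\Psi(\infty)=\infty$, so $1<z_p<\infty$. For $1<z<z_p$, (6) and Proposition 2 give

$$
\limsup_n(\mathbf EX_n)^{1/n}\le m/\sigma(z).
$$

For $z>z_p$, (6) and Proposition 4 give

$$
\liminf_n(\mathbf EX_n)^{1/n}\ge m/\sigma(z).
$$

Let $z\to z_p$ in both inequalities. ∎

**Proof of (ii).** For $p$ close to $p_c$, the number $h_p=\log z_p$ solves $\Psi(e^{h_p})=1/p$, and $h_p\to0$ as $p\uparrow p_c$. By (7), $\beta h_p^2\sim1/p-1/p_c\sim\varepsilon/p_c^2$. Hence

$$
\kappa(p)=\log\frac{\sigma(e^{h_p})}m\sim\frac{m-1}2\,h_p\sim\frac{m-1}{2p_c\sqrt\beta}\,\sqrt\varepsilon .
$$

This already completes the proof of Theorem A and of the dual conjecture.

To put the constant in closed form, write $\sigma(z)^k=m^k\,\mathbf E\,z^{J_k}$, where $J_k$ is a sum of $k$ independent uniform variables on $\{0,\dots,m-1\}$. The law of $J_k$ is symmetric about $\mu=k(m-1)/2$ and has variance $v=k(m^2-1)/12$. For the cubic $f(x)=x(x-1)(2x-1)$, it follows that

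$$
\begin{aligned}
\mathbf Ef(J_k)&=f(\mu)+\tfrac v2f''(\mu)=(2\mu-1)(\mu^2-\mu+3v)\\
&=\tfrac14(m-1)^2\,k(k+1)\big((m-1)k-1\big).
\end{aligned}
$$

Therefore

$$
\begin{aligned}
\beta&=\frac16\sum_{k\ge1}\mathbf P(X^*=k)\,m^k\,\mathbf Ef(J_k)\\
&=\frac{(m-1)^2}{24}\,\mathbf E\big[X^*(X^*+1)((m-1)X^*-1)\,m^{X^*}\big],
\end{aligned}
$$

and so $(m-1)/(2p_c\sqrt\beta)=K$. ∎

**Proof of (iii).** Let $1<u<\sigma(z_p)$, and take $z\in(1,z_p)$ with $\sigma(z)\ge u$. By Proposition 2,

$$
(u-1)\,\mathbf EX_n\le\mathbf E\,u^{X_n}-1\le\mathbf E\,\sigma(z)^{X_n}-1\le C\,(m/\sigma(z))^n .
$$

Let $n\to\infty$ and then $z\uparrow z_p$. Together with (i), this proves the claim for $\mathbf E\,u^{X_n}-1$.

The same bound shows that $\sup_n\mathbf E(X_n^\gamma)<\infty$ for every $\gamma>1$. By Hölder's inequality,

$$
\mathbf P(X_n\ge1)\le\mathbf EX_n\le\big(\mathbf E(X_n^\gamma)\big)^{1/\gamma}\,\mathbf P(X_n\ge1)^{1-1/\gamma}.
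$$

Letting $n\to\infty$ and then $\gamma\to\infty$ proves the claim for $\mathbf P(X_n\ge1)$. ∎

**Example.** Take $m=2$ and $X^*=2$. Then $\Psi(z)=3+z+1/z$ and $p_c=1/5$. Solving $\Psi(z)=1/p$ gives

$$
\lim_{n\to\infty}(\mathbf EX_n)^{1/n}=1-\sqrt{\frac{1-5p}{1-p}}\qquad(0<p<1/5).
$$

In particular $\kappa(p)\sim\frac52\sqrt{p_c-p}$, in agreement with (ii).

## 6. Sources of the ideas

The generating function approach and recursion (3) go back to [6]. The pair $(s,t)$ is found by rewriting (3) in terms of $\varphi_n(u)=uH_n(u)/(u-1)$:

$$
\varphi_{n+1}(u)=g(u)\,\varphi_n(u)^m+c_n,\qquad g(u)=\frac{(u-1)^{m-1}}{u^m}.
$$

The function $g$ increases on $(1,m)$ and decreases on $(m,\infty)$. Our points $t<m<s$ are the pairs with $g(t)=g(s)$.

Dividing (4) by $z-1$ and letting $z\downarrow1$ recovers the classical identity of [6] (see [2] for general $m$):

$$
\delta_{n+1}=\delta_n\,H_n(m)^{m-1},\qquad\delta_n=H_n(m)-m(m-1)H_n'(m).
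$$

Lemma 2.3 of [4] uses the boundedness of $\delta_n$ to bound $\prod_nH_n(m)$, and Proposition 2 applies the same idea to $d_n$. The gain is that we control $H_n$ directly at a point $s>m$, where the standard contraction argument (compare [3, Lemma 4.5]) applies at once.

Inequality (5) appears in [2] and in [4, Remark 1.2]. The idea of merging about $n/j$ large values in $O(\log n)$ generations comes from the proof of [4, Lemma 3.4]. There it requires precise input about the critical system. Here it is used in the opposite direction, to deduce tail bounds from decay of the mean, and requires no such input.

## References

Statement numbers refer to the arXiv versions.

[1] X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, *The Derrida–Retaux conjecture on recursive models*, Ann. Probab. 49 (2021). arXiv:1907.01601.

[2] X. Chen, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, *A max-type recursive model: some properties and open questions*, in Sojourns in Probability Theory and Statistical Physics III, Springer, 2019. arXiv:1705.04787.

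[3] X. Chen, Y. Hu and Z. Shi, *The sustainability probability for the critical Derrida–Retaux model*, Probab. Theory Related Fields 182 (2022). arXiv:2108.05610.

[4] X. Chen, Y. Hu and Z. Shi, *The dual Derrida–Retaux conjecture*, Stochastic Process. Appl. 171 (2024), 104332. arXiv:2306.12717.

[5] X. Chen and Z. Shi, *The stable Derrida–Retaux system at criticality*. arXiv:2006.06140.

[6] P. Collet, J.-P. Eckmann, V. Glaser and A. Martin, *Study of the iterations of a mapping associated to a spin glass model*, Comm. Math. Phys. 94 (1984), 353–370.

[7] B. Derrida and M. Retaux, *The depinning transition in presence of disorder: a toy model*, J. Stat. Phys. 156 (2014), 268–290.

[8] Y. Hu, B. Mallein and M. Pain, *An exactly solvable continuous-time Derrida–Retaux model*, Comm. Math. Phys. 375 (2020). arXiv:1811.08749.

[9] Z. Li and R. Zhang, *Asymptotic behavior of the generalized Derrida–Retaux recursive model*, J. Stat. Phys. 192 (2025), article 98. arXiv:2411.13068.
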